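\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\EE}{\mathbb E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Noncommutative Burkholder-Davis-Gundy inequalities]{Stopping projections and $\Phi$-moment Burkholder-Davis-Gundy inequalities of noncommutative martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
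We prove a noncommutative Burkholder-Davis-Gundy inequality for every Orlicz function $\Phi$ with the $\Delta_2$-condition, the maximal and square functions being both measured through compressions by projections. This extends the $\Phi$-moment inequalities of Bekjan and Chen to the whole classical range. For $\Phi(t)=t$ it is a Davis theorem for the Pisier-Xu space $\mathcal H^1$, and it yields the inclusion $\mathcal H^1_{\max}\subset\mathcal H^1$ asked for by Junge and Xu. The main tools are a stopping theorem, which says that Cuculescu's projections are nearly optimal for arbitrary self-adjoint sequences, and a Khintchine inequality for distribution functions.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $f=(f_n)$ be a martingale on a probability space and $\Phi$ an Orlicz function satisfying the $\Delta_2$-condition. The theorem of Burkholder, Davis and Gundy \cite{BDG} states that
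\begin{equation}\label{eq:classical}
\EE\,\Phi\Big(\sup_n|f_n|\Big)\approx \EE\,\Phi\Big[\Big(\sum_n|df_n|^2\Big)^{1/2}\Big].
\end{equation}
The case $\Phi(t)=t$ is due to Davis \cite{Da}. When the indices of $\Phi$ satisfy $1<p_\Phi\le q_\Phi<\infty$, the left side can be replaced by $\sup_n\EE\,\Phi(|f_n|)$. Our aim is to prove a noncommutative form of \eqref{eq:classical} under the classical hypothesis alone.

Let $x=(x_n)$ be a martingale in a finite von Neumann algebra $(\M,\tau)$. For a sequence $a$ write $S_C(a)=(\sum|a_n|^2)^{1/2}$ and $S_R(a)=(\sum|a_n^*|^2)^{1/2}$. Extending the $L_p$-inequalities of Pisier and Xu \cite{PX}, Bekjan and Chen \cite{BC} obtained
\begin{equation}\label{eq:old1}
\sup_n\tau\big(\Phi(|x_n|)\big)\approx \sH_\Phi(x):=\inf_{x=y+z}\Big\{\tau\big(\Phi[S_C(dy)]\big)+\tau\big(\Phi[S_R(dz)]\big)\Big\}
\end{equation}
for $1<p_\Phi\le q_\Phi<2$, where $y$ and $z$ are martingales, and
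\begin{equation}\label{eq:old2}
\sup_n\tau\big(\Phi(|x_n|)\big)\approx \max\Big\{\tau\big(\Phi[S_C(dx)]\big),\ \tau\big(\Phi[S_R(dx)]\big)\Big\}
\end{equation}
for $2<p_\Phi\le q_\Phi<\infty$. They left open the range $p_\Phi\le2\le q_\Phi$. Dirksen and Ricard \cite{DR} proved the upper estimate in \eqref{eq:old2} for all $1<p_\Phi\le q_\Phi<\infty$, thereby also closing a gap in the original proof. Jiao, Sukochev, Zanin and Zhou \cite{JSZZ} relaxed the conditions at the index $2$ to $2$-concavity and $2$-convexity. For norms of Rademacher or free sums in interpolation spaces, deterministic equivalents which remain valid across the index $2$ were found by Pisier \cite{Pi} and Cadilhac \cite{Ca}.

Maximal versions of \eqref{eq:old1} and \eqref{eq:old2}, based on the factorizations $x_n=aw_nb$ of \cite{J}, were given in \cite{BCO}, again for $p_\Phi>1$. At the endpoint, Junge and Xu \cite{JX} showed that the Hardy space $\mathcal H^1$ need not be contained in the space $\mathcal H^1_{\max}$ defined by such factorizations, and they asked whether $\mathcal H^1_{\max}\subset\mathcal H^1$. A substitute for Davis' theorem in terms of asymmetric maximal norms is due to Hong, Junge and Parcet \cite{HJP}.

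We now describe our results. For $s>0$ put
\begin{align*}
m_s(x)&=\inf\big\{\tau(1-e):\ \sup\nolimits_n\|ex_ne\|\le s\big\},\\
\sigma_s(dx)&=\inf\big\{\tau(1-e):\ \|S_C(e\,dx\,e)\|\le s,\ \|S_R(e\,dx\,e)\|\le s\big\},
\end{align*}
where $e$ runs over the projections of $\M$. If $\M$ is commutative, these are the distribution functions of the maximal function and of the square function. The quantity $m_s$ is the one appearing in noncommutative weak type maximal inequalities, and the associated Lorentz scale was studied by Cadilhac and Ricard \cite{CR}. We prove that, for every Orlicz function $\Phi\in\Delta_2$,
\begin{equation}\label{eq:main}
\int_0^\infty m_s(x)\,d\Phi(s)\approx\int_0^\infty\sigma_s(dx)\,d\Phi(s).
\end{equation}
If in addition $p_\Phi>1$, both sides are equivalent to $\sup_n\tau(\Phi(|x_n|))$. This covers the range left open in \cite{BC}, and both hypotheses are necessary. A new square function cannot be avoided, since \eqref{eq:old1} and \eqref{eq:old2} both fail whenever $p_\Phi<2<q_\Phi$.

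If $q_\Phi<2$, with no condition on $p_\Phi$, both sides of \eqref{eq:main} are also equivalent to $\sH_\Phi(x)$. In particular,
\begin{equation}\label{eq:davis}
\|x\|_{\mathcal H^1}\approx\int_0^\infty m_s(x)\,ds\approx\sup_{N,\ \e_n=\pm1}\Big\|\sum_{n\le N}\e_ndx_n\Big\|_1 .
\end{equation}
So Davis' theorem does hold for the Pisier-Xu space, and the question of Junge and Xu has a positive answer.

The main difficulty is that a projection $e$ in the definition of $m_s(x)$ depends on the whole sequence $x$, while martingale arguments need adapted projections. We show, by following a Fuglede-Kadison determinant, that Cuculescu's step by step construction loses only a Hardy average against the best possible $e$. This gives a Davis decomposition controlled by the maximal function, and then the boundedness of martingale transforms for maximal $\Phi$-moments. To pass to square functions we compare $\sigma_s$ directly with the distribution function of a Rademacher sum.

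Section \ref{pre} contains notation and elementary estimates. The stopping theorem is proved in Section \ref{stop}. Martingale transforms are treated in Section \ref{trans} and Khintchine's inequalities in Section \ref{khin}. The main theorem is proved in Section \ref{BDG}. Section \ref{re} discusses sharpness and the case $0<p<1$.

Throughout, $C$ is a constant which may change from line to line, and $X\approx Y$ stands for $C^{-1}X\le Y\le CX$. Unless otherwise indicated, constants depend only on $\Phi$.

\section{Preliminaries}\label{pre}

\subsection{Noncommutative Orlicz spaces}

Let $\M$ be a finite von Neumann algebra with a normal faithful tracial state $\tau$, and $L_0(\M)$ the algebra of measurable operators. For $s\ge0$ let $\lambda_s(a)=\tau(\chi_{(s,\infty)}(|a|))$. We use freely the following facts (see \cite{FK}):
\[
\lambda_s(a^*)=\lambda_s(a),\qquad \lambda_{s+t}(a+b)\le\lambda_s(a)+\lambda_t(b),\qquad \lambda_s(uav)\le\lambda_s(a)
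\]
for contractions $u,v$. For projections $e,f$ we have $\lambda_0(ae)\le\tau(e)$ and $\tau(e-e\wedge f)\le\tau(1-f)$.

A function $\Phi:[0,\infty)\to[0,\infty)$ is \emph{moderate} if it is continuous and nondecreasing, vanishes exactly at $0$, and satisfies the $\Delta_2$-condition
\[
\Phi(2t)\le K\Phi(t),\qquad t>0 .
\]
The letter $K$ is reserved for this constant. An Orlicz function $\Phi\in\Delta_2$ is the same thing as a convex moderate function. For such $\Phi$, the space $L_\Phi(\M)$ consists of all $a$ for which $\tau(\Phi(|a|))=\int_0^\infty\lambda_s(a)\,d\Phi(s)$ is finite. With $\gamma(t)=\sup_s\Phi(ts)/\Phi(s)$, the indices of a moderate function are
\[
p_\Phi=\lim_{t\to0}\frac{\log\gamma(t)}{\log t},\qquad q_\Phi=\lim_{t\to\infty}\frac{\log\gamma(t)}{\log t}.
\]
If $h\ge0$ is nonincreasing and $l\in\mathbb Z\cup\{-\infty\}$, then
\begin{equation}\label{eq:dil}
\int_0^\infty h(s/2)\,d\Phi(s)\le K\int_0^\infty h\,d\Phi,\qquad \int_{2^l}^\infty h\,d\Phi\le K\sum_{j\ge l}\Phi(2^j)h(2^j).
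\end{equation}
For the first inequality it suffices to consider indicators of intervals $(0,t)$.

\begin{lemma}\label{le:hardy}
Let $\Phi$ be moderate, and suppose that
\begin{equation}\label{eq:lower}
t^{-p}\Phi(t)\ \text{is nondecreasing for some } p>0
\end{equation}
(if $\Phi$ is convex, this holds with $p=1$). Let $r>q_\Phi$. Then for every measurable $h\ge0$,
\[
\sum_{j\in\mathbb Z}\Phi(2^j)\Big(\int_{2^{j-5}}^\infty h(t)\frac{dt}t+2^{-jr}\int_0^{2^{j+5}}t^{r-1}h(t)\,dt\Big)\le C_{\Phi,r}\int_0^\infty h\,d\Phi .
\]
\end{lemma}

\begin{proof}
Fix $q_\Phi<r'<r$, so that $\gamma(c)\le Cc^{r'}$ for $c\ge1$. Summing geometric series, we get
\[
\sum_{2^j\le32t}\Phi(2^j)+t^r\sum_{2^j\ge t/32}2^{-jr}\Phi(2^j)\le C\Phi(t).
\]
Moreover $p\,\Phi(t)\,dt/t\le d\Phi(t)$ by \eqref{eq:lower}. Now apply Fubini's theorem.
\end{proof}

\subsection{Maximal and square distribution functions}

For a sequence $a=(a_n)$ in $L_0(\M)$ put $\|a\|_{\max}=\sup_n\|a_n\|$ and $\|a\|_{\rm sq}=\max\{\|S_C(a)\|,\|S_R(a)\|\}$. For infinite sequences, norms and $\Phi$-moments of $S_C(a)$ and $S_R(a)$ mean the suprema over finite sections. Both $\|\cdot\|_{\max}$ and $\|\cdot\|_{\rm sq}$ satisfy the triangle inequality and decrease under the compressions $a\mapsto eae=(ea_ne)$.

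\begin{definition}
For $s>0$ let
\[
m_s(a)=\inf\{\tau(1-e):\|eae\|_{\max}\le s\},\quad \sigma_s(a)=\inf\{\tau(1-e):\|eae\|_{\rm sq}\le s\},
\]
the infima being over all projections $e\in\M$. Set
\[
\sM_\Phi(a)=\int_0^\infty m_s(a)\,d\Phi(s),\qquad \sS_\Phi(a)=\int_0^\infty\sigma_s(a)\,d\Phi(s).
\]
\end{definition}

\begin{lemma}\label{le:basic}
Let $\rho$ stand for $m$ or $\sigma$. Then $\rho_s(a^*)=\rho_s(a)$, and the following hold.
\begin{enumerate}[\rm (1)]
\item If $eae=ebe$ for a projection $e$, then $\rho_s(a)\le\tau(1-e)+\rho_s(b)$.
\item If $a=\sum_ia^{(i)}$, the sum being finite in each coordinate, and $\sum_i s_i\le s$, then $\rho_s(a)\le\sum_i\rho_{s_i}(a^{(i)})$.
\item $\frac12\lambda_s(a_n)\le m_s(a)\le\sigma_s(a)\le\lambda_s(S_C(a))+\lambda_s(S_R(a))$.
\item If $-b\le a_n\le b$ for all $n$, then $m_s(a)\le\lambda_s(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), take the infimum of the projections involved. The first inequality in (3) follows from $a_n=ea_ne+(1-e)a_n+ea_n(1-e)$, and the second from $\|\cdot\|_{\max}\le\|\cdot\|_{\rm sq}$. For the third take $e=\chi_{[0,s]}(S_C(a))\wedge\chi_{[0,s]}(S_R(a))$. For (4) take $e=\chi_{[0,s]}(b)$.
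\end{proof}

By (2) and \eqref{eq:dil}, the functionals $F=\sM_\Phi$ and $F=\sS_\Phi$ satisfy
\begin{equation}\label{eq:quasi}
F(a+b)\le K\big(F(a)+F(b)\big),\qquad F\Big(\sum_{i\ge0}a^{(i)}\Big)\le\sum_{i\ge0}K^{i+1}F(a^{(i)}).
\end{equation}
The same is true of $\tau(\Phi(|\cdot|))$. It is also true of $\tau(\Phi[S_C(\cdot)])$ and $\tau(\Phi[S_R(\cdot)])$, because $S_C(a)$ is the modulus of a column matrix. This allows us to treat real and imaginary parts separately.

\subsection{Noncommutative martingales}

Let $(\M_n)_{n\ge0}$ be a filtration of $\M$ with trace preserving conditional expectations $\E_n$. Recall that $\tau(\Phi(|\E_na|))\le\tau(\Phi(|a|))$ for convex $\Phi$. An $L_\Phi$-martingale is a sequence $x_n\in L_\Phi(\M_n)$ with $\E_nx_{n+1}=x_n$. We put $x_{-1}=0$, $dx_n=x_n-x_{n-1}$ and $\E_{-1}=0$. A martingale is \emph{simple} if it has a finite length $N$ and $x_N\in\M$. A sequence $(u_n)$ is \emph{predictable} if $u_0\in\M_0$ and $u_n\in\M_{n-1}$ for $n\ge1$. For scalars $|\alpha_n|\le1$, the transform $T_\alpha x$ is the martingale with differences $\alpha_ndx_n$. Finally, $(\e_n)$ is a Rademacher sequence on a probability space $\Omega$ with expectation $\EE$.

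We rely on three known inequalities.
\begin{enumerate}[\rm (A)]
\item (Cuculescu \cite{Cu}) If $0\le b\in L_1(\M)$, then $m_s((\E_nb)_n)\le\|b\|_1/s$.
\item (Pisier-Xu \cite{PX}) For $2\le r<\infty$, $\|(T_\alpha x)_N\|_r\le C_r\|x_N\|_r$.
\item (Lust-Piquard, Pisier \cite{LP,LPP}) For $2\le r<\infty$ and finite sequences,
\[
\Big(\EE\Big\|\sum_n\e_na_n\Big\|_r^r\Big)^{1/r}\le C_r\max\{\|S_C(a)\|_r,\|S_R(a)\|_r\}.
\]
\end{enumerate}
If $b=b^*\in L_1(\M)$, then $\pm b\le s+(|b|-s)_+$. Hence (A) gives, for $r\ge1$,
\begin{equation}\label{eq:doob}
m_{2s}\big((\E_nb)_n\big)\le\frac1s\,\tau\big((|b|-s)_+\big)=\frac1s\int_s^\infty\lambda_t(b)\,dt\le\frac{\|b\|_r^r}{s^r}.
\end{equation}

\section{A stopping theorem}\label{stop}

Let $a=(a_n)_{0\le n\le N}$ be self-adjoint elements of $\M$. Their \emph{Cuculescu projections at level $s$} are defined by $q_{-1}(s)=1$ and
\[
q_n(s)=q_{n-1}(s)\,\chi_{[-s,s]}\big(q_{n-1}(s)a_nq_{n-1}(s)\big).
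\]
They decrease in $n$ and satisfy $\|q_n(s)a_nq_n(s)\|\le s$. Also $q_n(s)$ belongs to the von Neumann algebra generated by $a_0,\dots,a_n$. The next theorem assumes neither positivity nor any martingale property.

\begin{theorem}\label{th:stop}
For every finite self-adjoint sequence $a$ in $\M$ and every $s>0$,
\[
m_s(a)\le\tau\big(1-q_N(s)\big)\le96\int_{s/20}^\infty m_t(a)\,\frac{dt}t .
\]
\end{theorem}

We need two lemmas. In the first one the trace need not be normalized.

\begin{lemma}\label{le:angle}
Let $W,z\in\M$ with $0\le W\le1$, $z=z^*$ and $\|W^{1/2}zW^{1/2}\|\le1$. Then $p=\chi_{(5,\infty)}(|z|)$ satisfies $\tau(p)\le8\,\tau(p-pWp)$.
\end{lemma}

\begin{proof}
Let $w=W^{1/2}$ and $f=\chi_{[3/4,1]}(pWp)\le p$. Since $p-pWp\ge\frac14(p-f)$, it is enough to prove $\tau(f)\le\tau(p-f)$.

Suppose this fails. The right support of $(p-f)zwf$ has trace at most $\tau(p-f)$, so it is strictly smaller than $f$. Thus there is a unit vector $\xi=f\xi$ with $(p-f)zw\xi=0$. The vector $\eta=pzw\xi$ then lies in the range of $f$, whence $\|w\eta\|\ge\frac{\sqrt3}2\|\eta\|$.

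Put $\theta=\|w\xi\|^2\in[\frac34,1]$. As $w\ge W$, we have $\|pw\xi\|\ge\langle w\xi,\xi\rangle\ge\theta$. Consequently
\[
\|\eta\|=\|zpw\xi\|\ge5\theta\ge\frac{15}4,\qquad \|(1-p)w\xi\|^2\le\theta-\theta^2\le\frac3{16}.
\]
Using $\|z(1-p)\|\le5$ we arrive at the contradiction
\[
1\ge\|wzw\xi\|\ge\|w\eta\|-\|z(1-p)w\xi\|\ge\frac{15\sqrt3}8-\frac{5\sqrt3}4=\frac{5\sqrt3}8>1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{le:det}
Let $D\in\M$, $D\ge1$, and suppose $-D\le a_n\le D$ for all $n$. Then $\tau(1-q_N(5))\le8\,\tau(\log D)$.
\end{lemma}

\begin{proof}
Write $q_n=q_n(5)$ and $D_n=q_nDq_n$. Inverses and logarithms are taken in the relevant corners of $\M$. Fix $n$ and work in $q_{n-1}\M q_{n-1}$, with
\[
W=D_{n-1}^{-1},\qquad z=q_{n-1}a_nq_{n-1},\qquad p=q_{n-1}-q_n=\chi_{(5,\infty)}(|z|).
\]
Since $\pm z\le D_{n-1}$, Lemma \ref{le:angle} applies. With respect to $q_{n-1}=q_n+p$, and with $B=q_nDp$, the Schur complement formula reads
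\[
D_{n-1}=\begin{pmatrix}1&0\\ B^*D_n^{-1}&1\end{pmatrix}\begin{pmatrix}D_n&0\\0&(pWp)^{-1}\end{pmatrix}\begin{pmatrix}1&D_n^{-1}B\\0&1\end{pmatrix}.
\]
By \cite{FuK}, the map $g\mapsto\tau(\log|g|)$ is additive on products of invertible elements, and its value at $e^h$ is $\operatorname{Re}\tau(h)$. The two triangular factors are exponentials of off-diagonal elements, so they contribute $0$. Hence
\[
\tau(\log D_{n-1})-\tau(\log D_n)=-\tau\big(\log(pWp)\big)\ge\tau(p-pWp)\ge\tfrac18\,\tau(q_{n-1}-q_n).
\]
Sum over $n$ and use $\tau(\log D_N)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stop}]
The left inequality is clear. For the right one we may assume $s=20$. Let $t_j=2^{2^j}$ for $j\ge-1$. For $j\ge0$ choose projections $e_j$ with $\|e_jae_j\|_{\max}\le t_j$, taking $e_j=1$ as soon as $t_j\ge\|a\|_{\max}$. Put
\[
f_j=\bigwedge_{i\ge j}e_i,\qquad \pi_0=f_0,\qquad \pi_j=f_j-f_{j-1}\quad(j\ge1).
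\]
The $\pi_j$ form a finite partition of $1$, and $\tau(\pi_j)\le\tau(1-e_{j-1})$ for $j\ge1$. Moreover $\|\pi_ia_n\pi_j\|\le t_{\max(i,j)}\le t_it_j/2$. By the Cauchy-Schwarz inequality, for every vector $\xi$,
\[
|\langle a_n\xi,\xi\rangle|\le\frac12\Big(\sum_{j\ge0}t_j\|\pi_j\xi\|\Big)^2\le\sum_{j\ge0}2^jt_j^2\|\pi_j\xi\|^2 .
\]
Thus $\pm a_n/4\le D$, where $D=\sum_{j\ge0}2^{j-2}t_j^2\pi_j\ge1$. The number $\log(2^{j-2}t_j^2)$ is $0$ for $j=0$ and at most $3\cdot2^j\log2$ for $j\ge1$. Lemma \ref{le:det} applied to $a/4$ gives
\[
\tau\big(1-q_N(20)\big)\le48\log2\sum_{j\ge0}2^j\tau(1-e_j).
\]
Take the infimum over the $e_j$, and note that $2^jm_{t_j}(a)\log2\le2\int_{t_{j-1}}^{t_j}m_t(a)\,dt/t$.
\end{proof}

Following Randrianantoanina \cite{R}, we make the projections monotone in the level by setting
\[
Q_n^j(a)=\bigwedge_{i\ge j}q_n(2^i),\qquad j\in\mathbb Z .
\]
They decrease in $n$, increase in $j$, and equal $1$ if $n=-1$ or $j$ is large. They are adapted when $a$ is, and $\|Q_n^j(a)a_nQ_n^j(a)\|\le2^j$.

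\begin{corollary}\label{cor:stop}
If $\Phi$ is moderate and satisfies \eqref{eq:lower}, then
\[
\sum_{j\in\mathbb Z}\Phi(2^j)\,\tau\big(1-Q_N^j(a)\big)\le C\,\sM_\Phi(a).
\]
\end{corollary}

\begin{proof}
Since $\sum_{j\le i}\Phi(2^j)\le C\Phi(2^i)$, the sum is at most $C\sum_i\Phi(2^i)\tau(1-q_N(2^i))$. Apply Theorem \ref{th:stop} and Lemma \ref{le:hardy}.
\end{proof}

\section{Maximal $\Phi$-moment inequalities of martingale transforms}\label{trans}

\begin{theorem}\label{th:trans}
Let $\Phi\in\Delta_2$ be an Orlicz function. For all simple martingales $x$ and all scalars $|\alpha_n|\le1$,
\[
\sM_\Phi(T_\alpha x)\le C\,\sM_\Phi(x).
\]
\end{theorem}

We begin with martingales which admit a predictable control. The summation by parts below is familiar from \cite{R,PR}.

\begin{lemma}\label{le:pred}
Let $y$ be a simple self-adjoint martingale, and let $u_0\ge\dots\ge u_N$ be predictable projections with $\|u_ny_nu_n\|\le16s$ for all $n$. For $2\le r<\infty$ put
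\[
\Theta_r=\tau(1-u_N)+s^{-r}\int_0^{16s}t^{r-1}m_t(y)\,dt .
\]
Then for all $\alpha_n\in[-1,1]$,
\[
m_{s/2}(T_\alpha y)\le C_r\Theta_r,\qquad \sum_n\|u_ndy_nu_n\|_2^2\le Cs^2\Theta_2 .
\]
\end{lemma}

\begin{proof}
The operators $u_ndy_nu_n$ are the differences of a martingale $\tilde y$, and $\tilde y_N=b+b'$, where
\[
b=u_Ny_Nu_N,\qquad b'=\sum_{n<N}b_n,\qquad b_n=u_ny_nu_n-u_{n+1}y_nu_{n+1}.
\]
We have $\|b\|\le16s$ and $\lambda_t(b)\le\lambda_t(y_N)\le2m_t(y)$. Therefore
\[
\|b\|_r^r\le2r\int_0^{16s}t^{r-1}m_t(y)\,dt .
\]
The $b_n$ are orthogonal in $L_2(\M)$, since $u_{n+1}b_nu_{n+1}=0$ and $b_k=u_{n+1}b_ku_{n+1}$ for $k>n$. With $\pi_n=u_n-u_{n+1}$ we have $b_n=\pi_ny_nu_n+u_{n+1}y_n\pi_n$, so $\|b_n\|_2^2\le2(16s)^2\tau(\pi_n)$. Thus
\[
\|b'\|_2^2\le2(16s)^2\tau(1-u_N).
\]
The second assertion follows, because its left side equals $\|b+b'\|_2^2$.

For the first one, note that $T_\alpha y$ and $T_\alpha\tilde y$ have the same compression by $u_N$. Split $\tilde y$ into the martingales generated by $b$ and $b'$. By Lemma \ref{le:basic}, \eqref{eq:doob} and (B),
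\[
m_{s/2}(T_\alpha y)\le\tau(1-u_N)+C_rs^{-r}\|b\|_r^r+Cs^{-2}\|b'\|_2^2\le C_r\Theta_r .\qedhere
\]
\end{proof}

The next lemma is a noncommutative form of the decomposition in \cite{Da}. Unlike Perrin's version \cite{Pe}, which concerns square functions, it is controlled by the maximal function.

\begin{lemma}\label{le:davis}
Let $x$ be a simple self-adjoint martingale. There are simple self-adjoint martingales $y,z$ with $x=y+z$, and projections $u_n^j$ $(j\ge0)$, with the following properties. The $u_n^j$ are predictable and decreasing in $n$, increasing in $j$, equal to $1$ for large $j$, and
\[
\|u_n^jy_nu_n^j\|\le16\cdot2^j .
\]
For every Orlicz function $\Phi\in\Delta_2$,
\begin{align}
\sum_n\Big(\Phi(1)\|dz_n\|_1+\tau\big(\Phi(|dz_n|)\big)\Big)&\le C\,\sM_\Phi(x),\label{eq:z}\\
\sum_{j\ge0}\Phi(2^j)\,\tau(1-u_N^j)&\le C\big(\sM_\Phi(x)+\sM_\Phi(y)\big).\label{eq:u}
\end{align}
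\end{lemma}

\begin{proof}
Let $Q_n^j=Q_n^j(dx)$. Since $m_{2s}(dx)\le m_s(x)$, Corollary \ref{cor:stop} gives
\begin{equation}\label{eq:Q}
\sum_{j\ge0}\Phi(2^j)\,\tau(1-Q_N^j)\le C\,\sM_\Phi(x).
\end{equation}
For $j\ge0$ define self-adjoint elements of $\M_n$ by
\[
d_n^j=Q_n^{j+1}dx_nQ_n^{j+1}-Q_n^jdx_nQ_n^j,\qquad h_n^j=Q_{n-1}^jd_n^jQ_{n-1}^j .
\]
Both have norm at most $3\cdot2^j$ and vanish for large $j$. Put $h_n=\sum_{j\ge0}h_n^j$, $g_n=dx_n-h_n$, and
\[
dy_n=g_n-\E_{n-1}g_n,\qquad dz_n=h_n-\E_{n-1}h_n .
\]

We first estimate $z$. Let $\delta_n^j=Q_{n-1}^j-Q_n^j$. As $Q_n^jd_n^jQ_n^j=0$, we have $h_n^j=\delta_n^jd_n^jQ_{n-1}^j+Q_n^jd_n^j\delta_n^j$, so $\lambda_0(h_n^j)\le2\tau(\delta_n^j)$. Also $\|\sum_{i<j}h_n^i\|\le s_j:=3(2^j-1)$. Hence $\lambda_{s_j}(h_n)\le2\sum_{i\ge j}\tau(\delta_n^i)$ for $j\ge0$, and
\[
\tau\big(\Phi(|h_n|)\big)\le\sum_{j\ge0}\big(\Phi(s_{j+1})-\Phi(s_j)\big)\lambda_{s_j}(h_n)\le2\sum_{i\ge0}\Phi(2^{i+3})\tau(\delta_n^i).
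\]
Since $\tau(\Phi(|dz_n|))\le2K\tau(\Phi(|h_n|))$, summation over $n$ yields
\[
\sum_n\tau\big(\Phi(|dz_n|)\big)\le4K^4\sum_{j\ge0}\Phi(2^j)\,\tau(1-Q_N^j).
\]
Use this for $\Phi$ and for the function $t\mapsto t$. As $\Phi(1)2^j\le\Phi(2^j)$ for $j\ge0$, \eqref{eq:z} follows from \eqref{eq:Q}.

Next we estimate $y$. We have
\[
g_n=Q_n^0dx_nQ_n^0+\sum_{i\ge0}(d_n^i-h_n^i).
\]
If $i\ge j$, then $Q_{n-1}^j\le Q_{n-1}^i$, so compression by $Q_{n-1}^j$ annihilates $d_n^i-h_n^i$. Therefore $\|Q_{n-1}^jg_nQ_{n-1}^j\|\le1+6(2^j-1)$. Because $Q_{n-1}^j$ is predictable, we get $\|Q_{n-1}^jdy_nQ_{n-1}^j\|\le12\cdot2^j$. Now set
\[
u_n^j=Q_{n-1}^j(dx)\wedge Q_{n-1}^j(y).
\]
From $y_n=y_{n-1}+dy_n$ we obtain $\|u_n^jy_nu_n^j\|\le13\cdot2^j$. Finally, \eqref{eq:u} follows from \eqref{eq:Q} and Corollary \ref{cor:stop} applied to $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:trans}]
We may assume that $x$ is self-adjoint and $\alpha$ is real. Fix $r\ge2$ with $2^r>K$, and consider the Orlicz function
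\[
\psi(t)=\int_0^t\min(1,s^{r-1})\,ds .
\]
It satisfies $\psi(2t)\le2^r\psi(t)$, $\psi(t)\le t$, and $\psi(t)\ge t/r$ for $t\ge1$. We claim that
\begin{equation}\label{eq:K}
\int_1^\infty m_s(T_\alpha x)\,ds\le C_r\,\sM_\psi(x).
\end{equation}

Take $y,z,u_n^j$ from Lemma \ref{le:davis} and put $A=\sum_n|dz_n|$. By \eqref{eq:z} for $\psi$, we have $\|A\|_1\le C_r\sM_\psi(x)$. By Lemma \ref{le:basic}\,(4), both $m_s(z)$ and $m_s(T_\alpha z)$ are at most $\lambda_s(A)$. In particular $\sM_\psi(z)\le\|A\|_1$, and so $\sM_\psi(y)\le C_r\sM_\psi(x)$. Lemma \ref{le:pred} with $s=2^j$ now gives
\begin{align*}
\int_1^\infty m_s(T_\alpha x)\,ds&\le2\|A\|_1+\sum_{j\ge0}2^jm_{2^{j-1}}(T_\alpha y)\\
&\le2\|A\|_1+C_r\sum_{j\ge0}2^j\tau(1-u_N^j)\\
&\qquad+C_r\sum_{j\ge0}2^{j(1-r)}\int_0^{2^{j+4}}t^{r-1}m_t(y)\,dt .
\end{align*}
The first sum on the right is at most $C_r\sM_\psi(x)$ by \eqref{eq:u}. By Fubini's theorem the second is at most $C_r\int_0^\infty\min(1,t^{r-1})m_t(y)\,dt=C_r\sM_\psi(y)$. This proves \eqref{eq:K}.

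Applying \eqref{eq:K} to $x/v$ we get, for $v>0$,
\begin{equation}\label{eq:Kv}
\int_v^\infty m_s(T_\alpha x)\,ds\le C_r\int_0^\infty\min\big(1,(s/v)^{r-1}\big)m_s(x)\,ds .
\end{equation}
By monotone convergence this also holds for $v=0$, the minimum being read as $1$. Let $\Phi'$ be the right derivative of $\Phi$, and $\mu$ the measure on $[0,\infty)$ with $\mu([0,s])=\Phi'(s)$. Integrate \eqref{eq:Kv} against $d\mu(v)$. The left side becomes $\sM_\Phi(T_\alpha x)$. For the right side, convexity gives $\Phi(t)\le t\Phi'(t)\le\Phi(2t)$, hence $\Phi'(2^{i+1}s)\le K^{i+2}2^{-i-1}\Phi'(s)$. Since $2^r>K$,
\[
\int\min\big(1,(s/v)^{r-1}\big)\,d\mu(v)\le\Phi'(s)+\sum_{i\ge0}2^{-i(r-1)}\Phi'(2^{i+1}s)\le C\Phi'(s).
\]
So the right side is at most $C\,\sM_\Phi(x)$.
\end{proof}

\section{$\Phi$-moment Khintchine inequalities}\label{khin}

In this section $a=(a_n)_{0\le n\le N}$ is a finite sequence in $L_0(\M)$, and $X=(X_n)_{n\le N}$ is the random sequence $X_n=\sum_{k\le n}\e_ka_k$. We take $\Omega=\{\pm1\}^{N+1}$ and equip $\N=L_\infty(\Omega)\otimes\M$ with the trace $\EE\otimes\tau$.

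\begin{theorem}\label{th:khin}
For all $s>0$ and $1\le r<\infty$,
\begin{align}
\sigma_{6s}(a)&\le96\,\EE\,\lambda_s(X_N),\label{eq:khlow}\\
\EE\,m_s(X)&\le C_r\sum_{j\ge0}2^{-jr}\sigma_{2^{-j}s}(a).\label{eq:khup}
\end{align}
Consequently, for every moderate function $\Phi$, convex or not,
\begin{equation}\label{eq:khphi}
\EE\,\tau\big(\Phi(|X_N|)\big)\approx\EE\,\sM_\Phi(X)\approx\sS_\Phi(a).
\end{equation}
\end{theorem}

The lower estimate rests on the equation for the resolvent of an operator-valued semicircular element. Its solvability is due to Helton, Rashidi Far and Speicher \cite{HRS}. We include a short proof of the case we need.

\begin{lemma}\label{le:dyson}
Let $a_n\in\M$ be self-adjoint and $\eta(v)=\sum_na_nva_n$. There is an invertible $v\in\M$ with $0\le v\le1$ and $v^{-1}=1+\eta(v)$.
\end{lemma}

\begin{proof}
Let $G(v)=(1+\eta(v))^{-1}$, $L=\|\eta(1)\|$ and $\theta=L/(1+L)$. Suppose $0\le v,v'\le1$ and $v\le(1+\delta)v'$ with $\delta\ge0$. Since $\eta(v')\le\theta(1+\eta(v'))$, we have $1+\eta(v)\le(1+\theta\delta)(1+\eta(v'))$. Hence $G(v')\le(1+\theta\delta)G(v)$. Put $v_0=1$ and $v_{k+1}=G(v_k)$. By induction, each of $v_k,v_{k+1}$ is at most $1+L\theta^k$ times the other. Thus $\|v_{k+1}-v_k\|\le L\theta^k$, and $(v_k)$ converges to a fixed point of $G$.
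\end{proof}

\begin{proof}[Proof of Theorem \ref{th:khin}]
We start with \eqref{eq:khlow}. Assume first that the $a_n$ are bounded and self-adjoint. Take $v$ from Lemma \ref{le:dyson}, and put $e=\chi_{[1/2,1]}(v)$ and $p=1-e$. As $e\le2v$,
\[
\sum_n(ea_ne)^2=e\eta(e)e\le2e(v^{-1}-1)e\le2 .
\]
So $\sigma_{\sqrt2}(a)\le\tau(p)$. We bound $\tau(p)$ by the Paley-Zygmund argument.

The operators $b_n=v^{1/2}a_nv^{1/2}$ satisfy $\sum_nb_n^2=v^{1/2}\eta(v)v^{1/2}=1-v$. Let $c_n=b_np$ and
\[
U=\sum_n\e_nc_n=v^{1/2}X_Nv^{1/2}p\in\N .
\]
Then $\|c\|_{\rm sq}\le1$ and $\beta:=\|U\|_2^2=\tau(p(1-v))\ge\tau(p)/2$. Expand the fourth moment and use $|\tau(c_k^*c_lc_k^*c_l)|\le\|c_k^*c_l\|_2^2=\tau(c_kc_k^*c_lc_l^*)$. This gives
\[
\|U\|_4^4\le\tau\big(S_C(c)^4\big)+2\tau\big(S_R(c)^4\big)\le3\beta .
\]
Since $U=Up$, splitting $|U|$ at the level $1/2$ yields
\[
\beta\le\tfrac14\tau(p)+\|U\|_4^2\big(\EE\lambda_{1/2}(U)\big)^{1/2}\le\tfrac12\beta+\big(3\beta\,\EE\lambda_{1/2}(U)\big)^{1/2}.
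\]
Therefore $\tau(p)\le2\beta\le24\,\EE\lambda_{1/2}(U)\le24\,\EE\lambda_{1/2}(X_N)$. By homogeneity, $\sigma_{3s}(a)\le24\,\EE\lambda_s(X_N)$.

For general bounded $a_n$, apply this to the real and imaginary parts. Both $\lambda_s(\operatorname{Re}X_N)$ and $\lambda_s(\operatorname{Im}X_N)$ are at most $2\lambda_s(X_N)$, so \eqref{eq:khlow} follows. For unbounded $a_n$, choose a projection $f$ with $\tau(1-f)$ arbitrarily small and $faf$ bounded. Then use $\sigma_{6s}(a)\le\tau(1-f)+\sigma_{6s}(faf)$ and $\lambda_s(fX_Nf)\le\lambda_s(X_N)$.

We turn to \eqref{eq:khup}, where we may take $s=1$. As in \cite{DR}, we cut the coefficients by projections. For $j\ge0$ let $e_j$ be any projection with $\|e_jae_j\|_{\rm sq}\le2^{-j}$. Put $f_j=e_0\wedge\dots\wedge e_j$ and $\pi_j=f_j-f_{j+1}$, so that $\tau(\pi_j)\le\tau(1-e_{j+1})$. Then $f_0af_0=\sum_{j\ge0}a^{(j)}$ in norm, where
\[
a^{(j)}=f_jaf_j-f_{j+1}af_{j+1}=\pi_jaf_j+f_{j+1}a\pi_j .
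\]
We have $\|a^{(j)}\|_{\rm sq}\le2^{1-j}$ and $\sum_n\|a_n^{(j)}\|_2^2\le2\cdot4^{-j}\tau(\pi_j)$. So the $L_{2r}$-norms of $S_C(a^{(j)})$ and $S_R(a^{(j)})$ are at most $2^{1-j}\tau(\pi_j)^{1/(2r)}$. By (C),
\[
\|f_0X_Nf_0\|_{L_{2r}(\N)}\le C_r\sum_{j\ge0}2^{-j}\tau(\pi_j)^{1/(2r)}\le C_r\Big(\sup_j2^{-jr}\tau(\pi_j)\Big)^{1/(2r)}.
\]
The sequence $f_0Xf_0$ is a martingale in $\N$, and a projection of $\N$ is a family of projections of $\M$ indexed by $\Omega$. Applying \eqref{eq:doob} in $\N$ to the real and imaginary parts, we obtain
\[
\EE\,m_1(X)\le\tau(1-f_0)+C_r\|f_0X_Nf_0\|_{L_{2r}(\N)}^{2r}\le C_r\sum_{j\ge0}2^{-jr}\tau(1-e_j).
\]
Taking the infimum over the $e_j$ gives \eqref{eq:khup}.

Finally, choose $r$ with $2^r>K$ and integrate against $d\Phi(s)$. By \eqref{eq:dil} and Lemma \ref{le:basic}\,(3),
\[
\sS_\Phi(a)\le C\,\EE\,\tau\big(\Phi(|X_N|)\big)\le C\,\EE\,\sM_\Phi(X)\le C\sum_{j\ge0}(2^{-r}K)^j\,\sS_\Phi(a).\qedhere
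\]
\end{proof}

\begin{remark}
Inequality \eqref{eq:khlow} is a Khintchine inequality in $L_0$. For $L_p$ with $0<p<1$, the Khintchine inequality is due to Pisier and Ricard \cite{PiR}. Taking $r=3$ in \eqref{eq:khup}, we also get
\[
\|X_N\|_{L_{2,\infty}(\N)}\approx\sup_{s>0}s\,\sigma_s(a)^{1/2},
\]
to be compared with the descriptions in \cite{Pi,Ca}.
\end{remark}

\section{$\Phi$-moment Burkholder-Davis-Gundy inequalities}\label{BDG}

For a martingale $x$ let $\sH_\Phi(x)$ be as in \eqref{eq:old1}, and put
\[
\sR_\Phi(x)=\sup_N\EE\,\tau\Big(\Phi\Big[\Big|\sum_{n\le N}\e_ndx_n\Big|\Big]\Big),\quad
\sU_\Phi(x)=\sup_{N,\ \e_n=\pm1}\tau\Big(\Phi\Big[\Big|\sum_{n\le N}\e_ndx_n\Big|\Big]\Big).
\]

\begin{theorem}\label{th:BDG}
Let $\Phi\in\Delta_2$ be an Orlicz function and $x=(x_n)_{n\ge0}$ an $L_\Phi$-martingale.
\begin{enumerate}[\rm (1)]
\item We have $\sM_\Phi(x)\approx\sS_\Phi(dx)\approx\sR_\Phi(x)\approx\sU_\Phi(x)$.
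\item If $q_\Phi<2$, these quantities are equivalent to $\sH_\Phi(x)$.
\item If $p_\Phi>1$, they are equivalent to $\sup_n\tau(\Phi(|x_n|))$.
\end{enumerate}
All constants depend only on $\Phi$.
\end{theorem}

\begin{proof}
\emph{Step 1: assertion (1) for simple martingales.} For any signs $\e$ we have $T_\e T_\e x=x$, so $\sM_\Phi(x)\approx\sM_\Phi(T_\e x)$ by Theorem \ref{th:trans}. Average over the signs and apply \eqref{eq:khphi} to $a=dx$ and to its initial sections. This gives $\sM_\Phi(x)\approx\sS_\Phi(dx)\approx\sR_\Phi(x)$. Moreover
\[
\sR_\Phi(x)\le\sU_\Phi(x)\le2\sup_\e\sM_\Phi(T_\e x)\le C\,\sM_\Phi(x).
\]

\emph{Step 2: assertion (2) for simple martingales.} Here Lemma \ref{le:hardy} is available with $r=2$. Let $a$ be a finite sequence, and put
\[
e=\chi_{[0,s]}(S_C(a)),\qquad f=\chi_{[0,s^2]}\Big(\sum_na_nea_n^*\Big),\qquad g=e\wedge f .
\]
Then $\|gag\|_{\rm sq}\le s$, so
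\[
\sigma_s(a)\le\tau(1-e)+s^{-2}\tau\big(S_C(a)^2e\big)=2s^{-2}\int_0^st\,\lambda_t(S_C(a))\,dt .
\]
By \eqref{eq:dil} and Lemma \ref{le:hardy}, $\sS_\Phi(a)\le C\tau(\Phi[S_C(a)])$. The same holds for rows. Hence $\sS_\Phi(dx)\le C\,\sH_\Phi(x)$ by \eqref{eq:quasi}.

For the converse we may assume that $x$ is self-adjoint. Take $y,z,u_n^j$ from Lemma \ref{le:davis}. For any finite sequence $a$ and any projection $e$, writing $S_C(a)=S_C(a)(1-e)+S_C(a)e$ shows that
\begin{equation}\label{eq:col}
\lambda_s(S_C(a))\le\tau(1-e)+s^{-2}\sum_n\|a_ne\|_2^2 .
\end{equation}
With $a=dz$ and $e=\bigwedge_n\chi_{[0,s]}(|dz_n|)$ this gives
\[
\lambda_s(S_C(dz))\le2s^{-2}\int_0^st\sum_n\lambda_t(dz_n)\,dt .
\]
By Lemma \ref{le:hardy} and \eqref{eq:z},
\begin{equation}\label{eq:Sz}
\tau\big(\Phi[S_C(dz)]\big)\le C\sum_n\tau\big(\Phi(|dz_n|)\big)\le C\,\sM_\Phi(x).
\end{equation}
Step 1 then gives $\sM_\Phi(z)\le C\,\sS_\Phi(dz)\le C\,\sM_\Phi(x)$, and so $\sM_\Phi(y)\le C\,\sM_\Phi(x)$.

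We split $y$ by triangular truncation, as in \cite{R}. Let $u_n^{-1}=0$ and $\pi_n^j=u_n^j-u_n^{j-1}$, and put
\[
c_n=\sum_{j\ge0}u_n^j\,dy_n\,\pi_n^j,\qquad c_n'=\sum_{j\ge1}\pi_n^j\,dy_n\,u_n^{j-1}.
\]
By predictability these are martingale differences, and $dy_n=c_n+c_n'$. The operators $c_nu_n^j$ and $u_n^jc_n'$ are the two triangular parts of $u_n^jdy_nu_n^j$ with respect to $\pi_n^0,\dots,\pi_n^j$. As $u_N^j\le u_n^j$, it follows that
\[
\|c_nu_N^j\|_2^2+\|u_N^jc_n'\|_2^2\le\|u_n^jdy_nu_n^j\|_2^2 .
\]
By \eqref{eq:col} and Lemma \ref{le:pred}, for $j\ge0$,
\[
\lambda_{2^j}(S_C(c))+\lambda_{2^j}(S_R(c'))\le C\tau(1-u_N^j)+C4^{-j}\int_0^{2^{j+4}}t\,m_t(y)\,dt .
\]
Multiply by $\Phi(2^j)$ and sum over $j\ge0$, using \eqref{eq:dil}, \eqref{eq:u} and Lemma \ref{le:hardy}. The levels $s<1$ contribute at most $\Phi(1)$ to each $\Phi$-moment. Since $dx=(c+dz)+c'$, we conclude with \eqref{eq:Sz} that
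\[
\sH_\Phi(x)\le C\big(\sM_\Phi(x)+\Phi(1)\big).
\]
The constant depends on $\Phi$ only through $\gamma$, which is unchanged when $\Phi$ is replaced by $\Phi(\delta\,\cdot)$. Applying the inequality to this function and to $x/\delta$ replaces $\Phi(1)$ by $\Phi(\delta)$. Let $\delta\to0$.

\emph{Step 3: general martingales.} Let $F(x)$ denote any of the quantities in (1), or $\sH_\Phi(x)$ if $q_\Phi<2$. Each of them satisfies the first inequality in \eqref{eq:quasi}.

Suppose first that $x$ has finite length $N$. Write $x=x'+x''$, where $x'$ is the simple martingale generated by $x_N\chi_{[0,L]}(|x_N|)$. As $L\to\infty$,
\[
F(x'')\le C_{\Phi,N}\sum_{n\le N}\tau\big(\Phi(|dx_n''|)\big)\longrightarrow0 .
\]
Thus (1) and (2) hold for all finite $L_\Phi$-martingales.

Now let $x$ be arbitrary, and let $x^N$ be $x$ stopped at time $N$. Since $F(x^N)\le F(x)$, we have $\sR_\Phi(x)\le CF(x)$. Also $\sU_\Phi(x)=\sup_N\sU_\Phi(x^N)\le C\,\sR_\Phi(x)$. It remains to bound the other quantities by $\sR_\Phi(x)$, which we assume finite.

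The sums $X_N=\sum_{n\le N}\e_ndx_n$ are then bounded in $L_1(L_\infty(\Omega)\overline\otimes\M)$. This space has cotype $2$ \cite{TJ}, so disjoint blocks $Y_i$ of the series satisfy $\sum_i\|Y_i\|_1^2\le C\sup_N\|X_N\|_1^2$. Hence $X_N$ converges in $L_1$. By Fatou's lemma the limit $X_\infty$ lies in $L_\Phi$, and $X_N=\EE(X_\infty\mid\e_0,\dots,\e_N)$. These conditional expectations are contractions of $L_\Phi$. They converge to the identity on bounded operators, which are dense because $\Phi\in\Delta_2$. So $X_N\to X_\infty$ in $L_\Phi$.

Given $\delta>0$, we can therefore choose $N_0<N_1<\cdots$ such that the martingales $x^{(i)}=x^{N_i}-x^{N_{i-1}}$ satisfy $\sR_\Phi(x^{(i)})\le\delta(2K)^{-i}$ for $i\ge1$. Put $x^{(0)}=x^{N_0}$. The second inequality in \eqref{eq:quasi} applies to $x=\sum_ix^{(i)}$. For $\sH_\Phi$, note here that a decomposition of $x^{(i)}$ can be taken with differences supported in the same block of indices. We obtain
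\[
F(x)\le\sum_{i\ge0}K^{i+1}F(x^{(i)})\le C\big(\sR_\Phi(x)+\delta\big).
\]
This proves (1) and (2).

\emph{Step 4: assertion (3).} By Lemma \ref{le:basic}\,(3), $\tau(\Phi(|x_n|))\le2\sM_\Phi(x)$. For the converse, (1) allows us to assume that $x$ has finite length $N$, and we may take $x$ self-adjoint. Since $p_\Phi>1$, there is $p>1$ with $\gamma(c)\le Cc^p$ for $c\le1$. Hence
\[
\int_0^t\frac{d\Phi(s)}s\le K\int_0^t\frac{\Phi(s)}{s^2}\,ds\le C\frac{\Phi(t)}t\le C\Phi'(t).
\]
By \eqref{eq:dil}, \eqref{eq:doob} and Fubini's theorem,
\[
\sM_\Phi(x)\le K\int_0^\infty\lambda_t(x_N)\int_0^t\frac{d\Phi(s)}s\,dt\le C\tau\big(\Phi(|x_N|)\big).\qedhere
\]
\end{proof}

For $\Phi(t)=t$, the quantity $\sH_\Phi(x)$ is the norm of the Hardy space $\mathcal H^1$ of \cite{PX}. As in \cite{JX}, let $\|x\|_{\mathcal H^1_{\max}}$ be the infimum of $\|a\|_2\|b\|_2$ over all factorizations $x_n=aw_nb$ with $a,b\in L_2(\M)$ and $\|w_n\|\le1$.

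\begin{corollary}\label{cor:davis}
The equivalences \eqref{eq:davis} hold with absolute constants for all $L_1$-martingales. Moreover $\|x\|_{\mathcal H^1}\le C\|x\|_{\mathcal H^1_{\max}}$, so that $\mathcal H^1_{\max}\subset\mathcal H^1$.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{th:BDG} for $\Phi(t)=t$. Let $x_n=aw_nb$ as above, normalized so that $\|a\|_2=\|b\|_2$. For $e=\chi_{[0,s]}(aa^*+b^*b)$ we have $\|ex_ne\|\le\|ea\|\,\|be\|\le s$. Thus $\int_0^\infty m_s(x)\,ds\le\tau(aa^*+b^*b)=2\|a\|_2\|b\|_2$.
\end{proof}

\begin{example}
The function $\Phi(t)=t^a\ln(1+t^b)$, with $a\ge1$ and $b>0$, has $p_\Phi=a$ and $q_\Phi=a+b$. The case $1<a\le2\le a+b$ is pointed out in \cite{BC} as one not covered there. Theorem \ref{th:BDG} gives $\sup_n\tau(\Phi(|x_n|))\approx\sS_\Phi(dx)$ for all $a>1$. It gives $\sM_\Phi(x)\approx\sS_\Phi(dx)$ for $a=1$ as well.
\end{example}

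\begin{example}
In $L_\infty(\Omega)\otimes M_n$ with the normalized trace, let $dx_k=t\e_k\otimes e_{k1}$ for $1\le k\le n$. Then
\[
\tau\big(\Phi(|x_n|)\big)=\frac{\Phi(t\sqrt n)}n,\qquad \tau\big(\Phi[S_R(dx)]\big)=\Phi(t).
\]
So \eqref{eq:old1} forces $\Phi(t\sqrt n)\le Cn\Phi(t)$, hence $q_\Phi\le2$. Likewise \eqref{eq:old2} forces $n\Phi(t)\le C\Phi(t\sqrt n)$, hence $p_\Phi\ge2$. Both formulas are therefore false when $p_\Phi<2<q_\Phi$.
\end{example}

\section{Remarks}\label{re}

(1)\; The $\Delta_2$-condition and the condition $p_\Phi>1$ in Theorem \ref{th:BDG} are necessary, already for commutative martingales. Take the four differences $t\e_1,\dots,t\e_4$. Then $\sS_\Phi(dx)=\Phi(2t)$, while $\sM_\Phi(x)\ge\tau(\Phi(|x_4|))\ge\Phi(4t)/8$. So $\Delta_2$ is needed in both (1) and (3).

Next let $x_n=2^{n-N}t\chi_{[0,2^{-n})}$, $0\le n\le N$, on $[0,1)$. By convexity $\sM_\Phi(x)\ge\frac N2\Phi(2^{-N}t)$, while $\sup_n\tau(\Phi(x_n))=2^{-N}\Phi(t)$. Thus the conclusion of (3) implies $\gamma(2^{-N})<2^{-N}$ for large $N$. Since $\gamma$ is submultiplicative, $p_\Phi>1$.

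\smallskip
(2)\; For general filtrations \eqref{eq:classical} fails when $\Phi(t)=t^p$ and $p<1$ (see \cite{BG}). As in the classical theory, convexity can be dropped if the filtration is \emph{regular}. This means that, for some constant $R$, we have $b\le R\,\E_{n-1}b$ for all $n\ge1$ and all positive $b\in\M_n$.

\begin{theorem}\label{th:reg}
Let the filtration be regular, and let $\Phi$ be a moderate function satisfying \eqref{eq:lower}, for instance $\Phi(t)=t^p$ with $0<p<\infty$. Then $\sM_\Phi(x)\approx\sS_\Phi(dx)$ for all simple martingales, with constants depending only on $\Phi$ and $R$.
\end{theorem}

\begin{proof}
Let $\pi\in\M_n$ be a projection, $n\ge1$. Put $b=\E_{n-1}\pi$ and let $\hat\pi\in\M_{n-1}$ be the support of $b$. From $\pi\le Rb$ we get $\pi\le\hat\pi$. For $\delta>0$, the operator $(b+\delta)^{-1/2}\pi(b+\delta)^{-1/2}$ is at most $R$, and its support has trace $\tau(\pi)$. Its trace equals $\tau(b(b+\delta)^{-1})$. Letting $\delta\to0$ gives $\tau(\hat\pi)\le R\tau(\pi)$.

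Let $x$ be self-adjoint and $j\in\mathbb Z$. Put $Q_n=Q_n^j(x)$ and $\pi_n=Q_{n-1}-Q_n$. Define $u_0=Q_0$ and $u_n=u_{n-1}\wedge(1-\hat\pi_n)$. These projections are predictable, $u_n\le Q_n$ by induction, and $\tau(1-u_N)\le R\tau(1-Q_N)$. Fix $r>\max(2,q_\Phi)$. By Lemma \ref{le:pred}, for all signs $\e$,
\[
m_{2^j}(T_\e x)\le C_rR\,\tau\big(1-Q_N^j(x)\big)+C_r2^{-jr}\int_0^{2^{j+4}}t^{r-1}m_t(x)\,dt .
\]
Corollary \ref{cor:stop} and Lemma \ref{le:hardy} give $\sM_\Phi(T_\e x)\le CR\,\sM_\Phi(x)$. This extends to all simple $x$ by \eqref{eq:quasi}. We conclude by \eqref{eq:khphi}, as in Step 1 of the proof of Theorem \ref{th:BDG}.
\end{proof}

(3)\; The maximal moments are, up to constants, the moments of one operator which does not depend on $\Phi$. For a finite self-adjoint sequence $a$ in $\M$ let
\[
a^\star=\sum_{j\in\mathbb Z}2^j\big(Q_N^j(a)-Q_N^{j-1}(a)\big).
\]
Then $m_s(a)\le\lambda_s(a^\star)$, and Corollary \ref{cor:stop} gives $\sM_\Phi(a)\le\tau(\Phi(a^\star))\le C\,\sM_\Phi(a)$. Operators of this kind serve as weak maximal functions in the good-$\lambda$ method of Jiao, Os\c{e}kowski and Wu \cite{JOW}.

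\smallskip
(4)\; We have worked with finite traces and have not optimized the constants. We have also not decided whether $\sH_\Phi(x)$ can be added to the list in Theorem \ref{th:BDG}\,(1) for $2$-concave functions with $p_\Phi=1$ and $q_\Phi=2$.

\begin{thebibliography}{99}

\bibitem{BC} T. N. Bekjan and Z. Chen, Interpolation and $\Phi$-moment inequalities of noncommutative martingales, \emph{Probab. Theory Related Fields} \textbf{152} (2012), 179--206.

\bibitem{BCO} T. N. Bekjan, Z. Chen and A. Os\c{e}kowski, Noncommutative maximal inequalities associated with convex functions, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017), 409--427.

\bibitem{BDG} D. L. Burkholder, B. Davis and R. F. Gundy, Integral inequalities for convex functions of operators on martingales, \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, Vol. II, 1972, 223--240.

\bibitem{BG} D. L. Burkholder and R. F. Gundy, Extrapolation and interpolation of quasi-linear operators on martingales, \emph{Acta Math.} \textbf{124} (1970), 249--304.

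\bibitem{Ca} L. Cadilhac, Noncommutative Khintchine inequalities in interpolation spaces of $L_p$-spaces, arXiv:1809.06091.

\bibitem{CR} L. Cadilhac and \'E. Ricard, Revisiting the Marcinkiewicz theorem for non commutative maximal functions, arXiv:2210.17201.

\bibitem{Cu} I. Cuculescu, Martingales on von Neumann algebras, \emph{J. Multivariate Anal.} \textbf{1} (1971), 17--27.

\bibitem{Da} B. Davis, On the integrability of the martingale square function, \emph{Israel J. Math.} \textbf{8} (1970), 187--190.

\bibitem{DR} S. Dirksen and \'E. Ricard, Some remarks on noncommutative Khintchine inequalities, \emph{Bull. Lond. Math. Soc.} \textbf{45} (2013), 618--624.

\bibitem{FK} T. Fack and H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} \textbf{123} (1986), 269--300.

\bibitem{FuK} B. Fuglede and R. V. Kadison, Determinant theory in finite factors, \emph{Ann. of Math.} \textbf{55} (1952), 520--530.

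\bibitem{HRS} J. W. Helton, R. Rashidi Far and R. Speicher, Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints, \emph{Int. Math. Res. Not.} (2007), no. 22.

\bibitem{HJP} G. Hong, M. Junge and J. Parcet, Algebraic Davis decomposition and asymmetric Doob inequalities, \emph{Comm. Math. Phys.} \textbf{346} (2016), 995--1019.

\bibitem{JOW} Y. Jiao, A. Os\c{e}kowski and L. Wu, Noncommutative good-$\lambda$ inequalities, preprint, 2018.

\bibitem{JSZZ} Y. Jiao, F. Sukochev, D. Zanin and D. Zhou, Johnson-Schechtman inequalities for noncommutative martingales, \emph{J. Funct. Anal.} \textbf{272} (2017), 976--1016.

\bibitem{J} M. Junge, Doob's inequality for non-commutative martingales, \emph{J. Reine Angew. Math.} \textbf{549} (2002), 149--190.

\bibitem{JX} M. Junge and Q. Xu, On the best constants in some non-commutative martingale inequalities, \emph{Bull. London Math. Soc.} \textbf{37} (2005), 243--253.

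\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, \emph{C. R. Acad. Sci. Paris} \textbf{303} (1986), 289--292.

\bibitem{LPP} F. Lust-Piquard and G. Pisier, Noncommutative Khintchine and Paley inequalities, \emph{Ark. Mat.} \textbf{29} (1991), 241--260.

\bibitem{PR} J. Parcet and N. Randrianantoanina, Gundy's decomposition for non-commutative martingales and applications, \emph{Proc. London Math. Soc.} \textbf{93} (2006), 227--252.

\bibitem{Pe} M. Perrin, A noncommutative Davis' decomposition for martingales, \emph{J. Lond. Math. Soc.} \textbf{80} (2009), 627--648.

\bibitem{Pi} G. Pisier, Real interpolation between row and column spaces, arXiv:1109.1860.

\bibitem{PiR} G. Pisier and \'E. Ricard, The non-commutative Khintchine inequalities for $0<p<1$, \emph{J. Inst. Math. Jussieu} \textbf{16} (2017), 1103--1123.

\bibitem{PX} G. Pisier and Q. Xu, Non-commutative martingale inequalities, \emph{Comm. Math. Phys.} \textbf{189} (1997), 667--698.

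\bibitem{R} N. Randrianantoanina, A weak type inequality for non-commutative martingales and applications, \emph{Proc. London Math. Soc.} \textbf{91} (2005), 509--542.

\bibitem{TJ} N. Tomczak-Jaegermann, The moduli of smoothness and convexity and the Rademacher averages of the trace classes $S_p$ $(1\le p<\infty)$, \emph{Studia Math.} \textbf{50} (1974), 163--182.

\end{thebibliography}

\end{document}
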